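\documentclass[english]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\bb}{\mathbf b}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Parabolic $A_\infty$ for the boundary flux]{Characterizations of parabolic $A_\infty$ for the boundary flux of a doubly nonlinear equation}
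\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B37, 35K92, 28A75}
\keywords{Parabolic Muckenhoupt weights, doubly nonlinear equation, time-varying domains, caloric measure, parabolic uniform rectifiability}

\begin{abstract}
We consider positive solutions to Trudinger's equation $\partial_t(u^{p-1})=\Delta_pu$, $1<p<\infty$, that vanish on a time-varying graph which is Lipschitz in the parabolic metric. The main result states that the boundary flux of every such solution is a parabolic Muckenhoupt weight with a time lag if and only if the graph satisfies a Carleson condition. This extends the theorems of Lewis--Murray and Bortz--Hofmann--Martell--Nystr\"om from the heat equation to every $p$. We also identify, up to a null set, the points at which the flux has positive density. The proofs rest on a logarithmic estimate at the boundary and a nonlinear square function estimate.
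\end{abstract}

\maketitle

\section{Introduction}

This paper studies positive solutions to the doubly nonlinear equation
\begin{equation}\label{eq:pde}
\partial_t(u^{p-1})-\dv(|Du|^{p-2}Du)=0,\qquad 1<p<\infty,
\end{equation}
in a time-varying domain $\Omega=\{(x,y,t)\in\R^n\times\R\times\R:y>\psi(x,t)\}$. Here $\psi$ is Lipschitz continuous in $x$ and H\"older continuous of order $1/p$ in $t$, which is the regularity preserved by the scaling of the equation. A solution that vanishes on $\partial\Omega$ has a flux through the boundary. This is a measure $\mu$ on $\R^{n+1}$, and in a smooth situation its density is $|Du|^{p-1}$ times the area element. We determine the domains in which $\mu$ is always given by a parabolic Muckenhoupt weight $w$, that is,
\begin{equation}\label{eq:Aq}
[w]_{A_q^+(\gamma)}=\sup_R\biggl(\fint_{R^-(\gamma)}w\biggr)\biggl(\fint_{R^+(\gamma)}w^{\frac1{1-q}}\biggr)^{q-1}<\infty
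\end{equation}
for some $1<q<\infty$. The sets $R^\pm(\gamma)$ are the two parts of a parabolic rectangle, separated by a time lag $0<\gamma<1$.

Theorem~\ref{thm:main} shows that this happens if and only if
\begin{equation}\label{eq:diff}
\sup_{R=R(z_0,r)}\fint_R\int_{-r^p}^{r^p}\frac{|\psi(x,t+\tau)-\psi(x,t)|^2}{|\tau|^{1+2/p}}\,d\tau\,dx\,dt<\infty .
\end{equation}
Equivalently, the $\beta$-numbers of $\psi$ satisfy a Carleson condition. For $p=2$ this is parabolic uniform rectifiability of the graph. The theorem holds for every $p$ and $n$ without any smallness assumption, and the condition is quadratic for every $p$. Theorem~\ref{thm:pointwise} is a pointwise counterpart for arbitrary $\psi$: up to a null set, $\mu$ has positive density exactly where the $\beta$-numbers are square summable. In particular, there are domains in which the flux of every positive solution is singular, see Corollary~\ref{cor:singular}. Example~\ref{ex:lag} shows that the time lag cannot be omitted even in a half-space.

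The question has two sources. The first is the theory of the weights \eqref{eq:Aq}, which Kinnunen and Saari~\cite{KS} designed for equation~\eqref{eq:pde}. Kinnunen and Myyryl\"ainen~\cite{KM} characterized the union of these classes by measure conditions, and Kong, Yang and Yuan~\cite{KYY} recently did so by reverse H\"older and reverse Jensen inequalities. The link to the equation in these works is an interior one, through Harnack's inequality and logarithmic estimates. The classical $A_\infty$ condition, however, owes much of its importance in partial differential equations to the boundary theory that began with Dahlberg's theorem~\cite{Dahlberg} on harmonic measure. Our results give the parabolic $A_\infty$ class the same role for \eqref{eq:pde}. The characterization in~\cite{KM} is one of the ingredients.

The second source is caloric measure. Fabes and Salsa~\cite{FS} proved the analogue of Dahlberg's theorem in Lipschitz cylinders, and Kaufman and Wu~\cite{KW} showed that it fails above general time-varying graphs. Lewis and Murray~\cite{LM} proved that a half-order time derivative of $\psi$ in $BMO$ is sufficient, see also Hofmann and Lewis~\cite{HL}. The necessity was open for about thirty years and was settled by Bortz, Hofmann, Martell and Nystr\"om~\cite{BHMN}. Bortz, Egert, Ferris and Saari~\cite{BEFS} characterized the absolute continuity of surface measure with respect to caloric measure by square summability of the $\beta$-numbers. For sets that are not graphs, see~\cite{BHHW} and its references. When $p=2$, our theorems are versions of the results in~\cite{LM,BHMN,BEFS}. For the stationary $p$-Laplace equation we refer to Lewis and Nystr\"om~\cite{LN08} and Hofmann, Le, Martell and Nystr\"om~\cite{HLMN}. Avelin, Kuusi and Nystr\"om~\cite{AKN} proved upper and lower bounds for the boundary measure of the evolutionary $p$-Laplace equation in cylinders. We are not aware of any earlier result on absolute continuity for \eqref{eq:pde} with $p\ne2$, even in Lipschitz cylinders.

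For $p\neq2$ there are no layer potentials and no Green representation, and the linearized equation degenerates where $Du=0$. Our proofs use neither a comparison principle between solutions nor a boundary Harnack inequality. For sufficiency, we apply Moser's logarithmic estimate~\cite{Moser} to the quotient of $u$ and a regularized distance, with a multiplier that solves a continuity equation exactly. The integrations by parts are in the spirit of Kenig and Pipher~\cite{KP}, and the corresponding quotient for linear elliptic equations is studied by Feneuil, Li and Mayboroda~\cite{FLM}. For necessity, we follow~\cite{BHMN} in proving a square function estimate in a sawtooth region. The identity used there goes back to Lewis and Nystr\"om~\cite{LN07}. Its direct analogue has a term with the wrong sign when $p$ is large, and we remove this term by working with the power $2(p-1)/(p-2)$ of the gradient.

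\section{Definition and properties of the boundary measure}

Let $n\ge1$ and $1<p<\infty$. For $z=(x,t)\in\R^{n+1}$ we write $\|z\|=\max\{|x|_\infty,|t|^{1/p}\}$, and distances in $\R^{n+1}$ refer to this metric. Its balls are the parabolic rectangles
\[
R=R(z,r)=Q(x,r)\times(t-r^p,t+r^p),\qquad Q(x,r)=\{x':|x'-x|_\infty<r\}.
\]
We write $\lambda R=R(z,\lambda r)$ and, for $0\le\gamma<1$,
\[
R^-(\gamma)=Q(x,r)\times(t-r^p,t-\gamma r^p),\qquad R^+(\gamma)=Q(x,r)\times(t+\gamma r^p,t+r^p).
\]
The mean value of $f$ over $E$ is $f_E=\fint_Ef$. The class $A_q^+(\gamma)$ consists of the weights that satisfy \eqref{eq:Aq}. The two-sided class $A_q$ is defined in the same way with both averages taken over $R$. We need the following part of \cite[Theorem~4.1]{KM}. The dependence of the constants is read from its proof.

\begin{theorem}\label{thm:KM}
Let $0<\gamma,\alpha,\delta<1$ and let $w$ be a weight with
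\[
|R^+(\gamma)\cap\{w<\delta w_{R^-(\gamma)}\}|<\alpha|R^+(\gamma)|
\]
for every parabolic rectangle $R$. Then $[w]_{A_q^+(\gamma)}\le C$, where $1<q<\infty$ and $C$ depend only on $n,p,\gamma,\alpha$ and $\delta$.
\end{theorem}

We fix $M\ge1$ and a function $\psi:\R^{n+1}\to\R$ with $|\psi(z)-\psi(z')|\le M\|z-z'\|$. Points of $\R^{n+2}$ are written as $(X,t)$ with $X=(x,y)$, and $D$ is the gradient in $X$. We set $d(X,t)=y-\psi(x,t)$, so that $\Omega=\{d>0\}$. Constants, including those in $\approx$ and $O(\cdot)$, depend on $n,p,M$ and on the parameters in the statement at hand. Translations and the dilations $(X,t)\mapsto(\lambda X,\lambda^pt)$ preserve both \eqref{eq:pde} and $M$, and solutions can be multiplied by positive constants.

\begin{definition}
The $\beta$-numbers of $\psi$ are
\[
\beta(z,s)=\inf_\ell\frac1s\biggl(\fint_{R(z,s)}|\psi(x',t')-\ell(x')|^2\,dx'\,dt'\biggr)^{1/2},
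\]
where $\ell$ runs over the affine functions on $\R^n$.
\end{definition}

Clearly $\beta\le M$, and
\begin{equation}\label{eq:betamono}
\beta(z,s)\le C(K)\beta(z',s')\quad\text{if }R(z,s)\subset R(z',s')\text{ and }s'\le Ks .
\end{equation}

We flatten the boundary by the map of Dahlberg, Kenig, Ne\v cas and Stein, as in~\cite{HL}. Let $\varphi\in C_0^\infty(R(0,1))$ be nonnegative and even in $x$, with integral one. Let $\varphi_s(x,t)=s^{-n-p}\varphi(x/s,t/s^p)$ and
\[
h(z,s)=\Lambda s+(\psi*\varphi_s)(z),\qquad s>0.
\]
Since $\ell*\varphi_s=\ell$ for affine functions $\ell$ of $x$, we have $|\nabla_xh|\le M$ and
\begin{equation}\label{eq:h}
|\partial_sh-\Lambda|\le C\beta(z,s),\qquad
|\partial_x^\alpha\partial_s^i\partial_t^jh|\le Cs^{1-m}\beta(z,s)\quad\text{if }m=|\alpha|+i+pj>1,
\end{equation}
with constants independent of $\Lambda$. We fix $\Lambda\ge2M$ so large that $|\partial_sh-\Lambda|\le\Lambda/2$. Then $\Gamma(z,s)=(x,h(z,s),t)$ is a diffeomorphism of $\R^{n+1}\times(0,\infty)$ onto $\Omega$ and
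\begin{equation}\label{eq:ds}
\tfrac12\Lambda s\le d(\Gamma(z,s))\le\tfrac32\Lambda s .
\end{equation}
As a function on $\Omega$, the coordinate $s$ satisfies $|Ds|+s^{p-1}|\partial_ts|\le C$. We write $\tu=u\circ\Gamma$ and use the cylinders
\[
\cC(z,r)=\{(x',y,t'):(x',t')\in R(z,r),\ |y-\psi(z)|<4\Lambda r\}.
\]

Let $a(\xi)=|\xi|^{p-2}\xi$. A nonnegative function $u$ with $u,Du\in L^p_{\mathrm{loc}}$ is a solution if $\partial_t(u^{p-1})-\dv a(Du)=0$ in the sense of distributions, and a subsolution if this distribution is nonpositive. We use four known results. In the first three, $U$ is an open box in $\R^{n+2}$, the set $E\subset U$ is compact, and the constants may depend on $U$ and $E$.

\begin{enumerate}[(A),topsep=5pt,itemsep=3pt]
\item A solution in $U$ is continuous and satisfies Harnack's inequality $u(X,t)\le C(\tau)u(X',t')$ for all points of $E$ with $t'-t\ge\tau>0$. See~\cite{Trudinger,KK,BDL}.
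\item A subsolution in $U$ satisfies $\operatorname{ess\,sup}_Eu\le C(\sigma)(\int_Uu^\sigma)^{1/\sigma}$ for every $\sigma>0$. See~\cite{Trudinger,KK}.
\item If a solution in $U$ satisfies $1/K\le u\le K$, then $u$ and $Du$ are bounded in a H\"older norm on $E$ by $C(K)$. Indeed, $u^{p-1}$ solves an evolutionary $p$-Laplace equation whose coefficient is a multiple of a power of $u$. It is H\"older continuous by~\cite{DiB}, and then the Schauder estimate \cite[Theorem~1.14]{BDGLS} applies. By the theory of uniformly parabolic equations, $u$ is smooth in the open set $\{Du\ne0\}$.
\item In a bounded Lipschitz domain, the Cauchy--Dirichlet problem with zero lateral values and initial values $0\le u_0\le1$ has a solution $0\le u\le1$. It is continuous in time with values in $L^p$ and satisfies $\frac{p-1}p\int u(t)^p+\int_0^t\!\int|Du|^p\le\frac{p-1}p\int u_0^p$. See~\cite{AL}.
\end{enumerate}

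\begin{definition}
The class $\cP(z,r)$ consists of the functions $u$ on $\cC(z,r)$ with $u,Du\in L^p_{\mathrm{loc}}(\cC(z,r))$ that vanish outside $\Omega$ and are positive solutions in $\Omega\cap\cC(z,r)$. The class $\cP$ is defined in the same way with $\R^{n+2}$ in place of $\cC(z,r)$.
\end{definition}

Thus the boundary values are taken in the Sobolev sense. Positive solutions that vanish continuously on $\partial\Omega$ are included, by the Caccioppoli inequality for $(u-\varepsilon)_+$. The boundary measure is provided by the following lemma.

\begin{lemma}\label{lem:measure}
Let $u\in\cP(z,r)$ or $u\in\cP$. Then $\hat\mu=\dv a(Du)-\partial_t(u^{p-1})$ is a nonnegative Radon measure supported on $\partial\Omega$. If $b\in C^1([0,\infty))$ has a bounded derivative and $B(u)=(p-1)\int_0^ub(\tau)\tau^{p-2}\,d\tau$, then
\begin{equation}\label{eq:renorm}
\partial_tB(u)-\dv\bigl(b(u)a(Du)\bigr)+b'(u)|Du|^p=-b(0)\hat\mu .
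\end{equation}
\end{lemma}

\begin{proof}
In $\Omega$ the function $u$ is continuous and positive, and a mollification in time shows that the left-hand side of \eqref{eq:renorm} vanishes there. Suppose that $b(0)=0$, so that $|b(u)|\le Cu$ and $|B(u)|\le Cu^p$. Multiply a test function by $\eta(s/\varepsilon)$, where $\eta$ is smooth, vanishes on $[0,1]$ and equals one on $[2,\infty)$. The terms with derivatives of this factor are bounded by
\[
C\int_{\{0<d<3\Lambda\varepsilon\}}\bigl(|Du|^p+\varepsilon^{-p}u^p\bigr)\le C\int_{\{0<d<3\Lambda\varepsilon\}}|Du|^p,
\]
where $(x,t)$ is restricted to a compact set and we used the Poincar\'e inequality on vertical lines. This tends to zero with $\varepsilon$, which proves \eqref{eq:renorm} when $b(0)=0$. Taking nondecreasing functions $b$ that increase to $1$ on $(0,\infty)$, we find that $\hat\mu\ge0$. For constant $b$ the formula is the definition of $\hat\mu$, and the general case follows by linearity.
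\end{proof}

\begin{definition}
The boundary measure $\mu=\mu_u$ is the image of $\hat\mu$ under the projection $(x,y,t)\mapsto(x,t)$. The density of its absolutely continuous part is denoted by $w=w_u$.
\end{definition}

In particular, $u$ is a subsolution, and it is locally bounded by (B). The choice $b(u)=u$ gives the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\frac{p-1}p\frac d{dt}\int u^p\eta^p\,dX+\frac12\int|Du|^p\eta^p\,dX\le C\int u^p\bigl(|D\eta|^p+|\partial_t\eta^p|\bigr)\,dX
\end{equation}
for nonnegative Lipschitz functions $\eta$ with compact support in $X$.

We close the section with cutoff functions for the sawtooth regions
\[
T_K(F,r)=\{(z,s):\dist(z,F)\le Ks,\ 0<s\le r\},\qquad F\subset\R^{n+1}.
\]

\begin{lemma}\label{lem:cutoff}
There is $K_0\ge3$ with the following property. Let $K\ge K_0$, $\varepsilon>0$ and $\delta(z)=\dist(z,F)+\varepsilon$, where $F$ is nonempty. There is a smooth function $\chi(z,s)$ such that $\chi=1$ if $\delta\le Ks$, $\chi=0$ if $\delta\ge4Ks$, and
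\[
0\le\partial_s\chi\le\frac Cs,\qquad|\nabla_x\chi|+s^{p-1}|\partial_t\chi|\le\frac CK\,\partial_s\chi .
\]
The constant $C$ does not depend on $K$, $\varepsilon$ or $F$.
\end{lemma}

\begin{proof}
Let $\chi=\chi_0(\rho)$, where $\rho=(\delta*\varphi_s)/(Ks)$ and $\chi_0$ is smooth and nonincreasing, with $\chi_0=1$ on $[0,2]$ and $\chi_0=0$ on $[3,\infty)$. Since $\delta$ is $1$-Lipschitz, we have $|\delta*\varphi_s-\delta|\le s$ and
\[
|s\partial_s\rho+\rho|+|s\nabla_x\rho|+|s^p\partial_t\rho|\le C/K.
\]
For large $K$ it follows that $1\le-s\partial_s\rho\le4$ wherever $2\le\rho\le3$, and the claims follow.
\end{proof}

\section{Time lag and estimates for the boundary measure}

The results of this section hold for every $\psi$. The first one is a Carleson estimate, in which the later point may also approach the boundary.

\begin{lemma}\label{lem:carleson}
Let $u\in\cP(z_0,2r)$ and $0<\tau<1$. There are constants $C,N\ge1$ such that
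\[
u(X,t)\le C\biggl(\frac r{d(X',t')}\biggr)^Nu(X',t')
\]
whenever $(X,t),(X',t')\in\Omega\cap\cC(z_0,r)$ and $t'-t\ge\tau r^p$.
\end{lemma}

\begin{proof}
We may assume that $r=1$, $z_0=0$ and $\psi(0)=0$. Consider first two points of $\Omega\cap\cC(0,3/2)$ with $t'-t\ge\tau/2$. Choose $0<\varepsilon\le1/(2M)$ with $(8\Lambda\varepsilon)^p\le\tau/8$, and follow the curves
\[
\lambda\mapsto(x,y+\lambda,t+(\varepsilon\lambda)^p)\quad\text{and}\quad\lambda\mapsto(x',y'+\lambda,t'-(\varepsilon\lambda)^p)
\]
from $\lambda=0$ until they reach the height $7\Lambda$. On the first curve $d\approx d(X,t)+\lambda$. We divide it into at most $C\log(C/d(X,t))$ arcs, on each of which the increment of $\lambda$ is comparable to a small multiple of $d$. Time increases by at least $cd^p$ on such an arc, so a rescaled form of (A) applies to its endpoints. The second curve is treated in the same way. The upper endpoints of the curves have time difference at least $\tau/4$, and we compare them by (A) in the box $\cC(0,2)\cap\{y>\Lambda\}\subset\Omega$. This gives
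\[
u(X,t)\le C\,d(X,t)^{-N}d(X',t')^{-N}u(X',t').
\]
Now fix $(X',t')$. Since $d^{-1/2}$ is locally integrable, the integral of $u^{1/(2N)}$ over $\cC(0,3/2)\cap\{t<t'-\tau/2\}$ is at most $C(d(X',t')^{-N}u(X',t'))^{1/(2N)}$. The claim follows from (B).
\end{proof}

Next we compare the solution with its boundary measure. The time lag appears in the first inequality.

\begin{lemma}\label{lem:cfms}
Let $0<\gamma<1$, $R=R(z,r)$ and $u\in\cP(z,4r)$. Then
\[
\frac1C\,\frac{\mu(R^-(\gamma))}{|R|}\le\biggl(\frac{\tu(z,r)}r\biggr)^{p-1}\le C\,\frac{\mu(2R)}{|R|}.
\]
\end{lemma}

\begin{proof}
Let $r=1$, $z=0$ and $\psi(0)=0$. Take a nonnegative cutoff function $\phi$ that equals one on the graph over $R^-(\gamma)$ and has compact support in $U=\cC(0,2)\cap\{t<-\gamma/2\}$. By \eqref{eq:cacc} and Lemma~\ref{lem:carleson},
\begin{equation}\label{eq:muupper}
\mu(R^-(\gamma))\le\int\bigl(u^{p-1}\partial_t\phi-a(Du)\cdot D\phi\bigr)\le C\sup_Uu^{p-1}\le C\tu(0,1)^{p-1}.
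\end{equation}

For the second inequality it suffices, by homogeneity, to show that $\mu(2R)\le1$ implies $\tu(0,1)\le C$. We use \eqref{eq:renorm} with $b(u)=(1+u)^{1-p}$. If $v=\log(1+u)$, then $b(u)a(Du)=a(Dv)$ and $|B(u)-(p-1)v|\le C$. Let $\eta(X)=\eta_1(x)\eta_2(y)$ be a cutoff function between the cross sections of $\cC(0,1)$ and $\cC(0,2)$, with $\eta_2$ nonincreasing for $y>0$. The function $Y(t)=\int B(u)\eta^p\,dX$ satisfies
\[
Y'=(p-1)\int|Dv|^p\eta^p\,dX-\int a(Dv)\cdot D\eta^p\,dX-\nu\ge c\int|Dv|^p\eta^p\,dX-C-\nu
\]
on $(-2^p,2^p)$, where $\nu$ is a nonnegative measure of mass at most one. Since $v=0$ for $y<-\Lambda$, we have $v\eta\le\int|\partial_yv|\eta\,dy$ on vertical lines. Hence $Y'\ge cY^p-C-\nu$, and
\[
Y(t)\ge Y(t_1)-C+c\int_{t_1}^tY^p
\]
for almost all $t_1<t$. If $Y(t_1)$ exceeded a large constant for some $t_1<1$, the right-hand side would blow up before the time $t_1+1$. As $Y$ is locally bounded, we conclude that $Y\le C$ almost everywhere on $(-1,1)$. Thus $u\le C$ at some point of $\cC(0,1)$ with $t>1/2$ and $y>2\Lambda$, and Lemma~\ref{lem:carleson} gives $\tu(0,1)\le C$.
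\end{proof}

In general $\mu$ is not doubling. We now construct one solution for which it is, and this also shows that $\cP$ is nonempty. The iteration over scales is in the spirit of Safonov and Yuan~\cite{SY}.

\begin{lemma}\label{lem:doubling}
There exists $u\in\cP$ such that $\mu(2R)\le C\mu(R)$ for every parabolic rectangle $R$.
\end{lemma}

\begin{proof}
Assume that $\psi(0)=0$. We first show that for every $\rho>0$ there is $u\in\cP(0,2\rho)$ with
\begin{equation}\label{eq:local}
u\le1,\qquad u\ge c(\delta)\quad\text{in }\cC(0,\rho)\cap\{d\ge\delta\rho\}\text{ for every }\delta>0 .
\end{equation}
By scaling, let $\rho=1$. Divide $(-2^p,2^p)$ into $j$ equal intervals $(t_i,t_{i+1})$. On each of them solve the problem in (D), in the cross section $\{X:|x|_\infty<2,\ \psi(x,t_i)<y<8\Lambda\}$, and extend the solution by zero. The initial value is $1$ on the first interval, and after that it is the restriction of the preceding final value. The resulting functions $u_j$ satisfy $0\le u_j\le1$ and $\iint|Du_j|^p\le C$. For large $j$ they are solutions near any given compact subset of $\Omega\cap\cC(0,2)$. Let $\eta(X)$ be a nonnegative bump function supported in the unit ball around $(0,3\Lambda)$. The equation and H\"older's inequality give
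\[
\int u_j(X,t)^{p-1}\eta\,dX\ge\int\eta\,dX-C(t+2^p)^{1/p}.
\]
Thus, at every time close to $-2^p$, we have $u_j\ge1/2$ somewhere in this ball. Harnack chains as in the proof of Lemma~\ref{lem:carleson} show that $u_j$ is bounded from below on compact subsets of $\Omega\cap\cC(0,2)$, uniformly for large $j$. On the set in \eqref{eq:local} the bound depends only on $n,p,M$ and $\delta$. By (C), a subsequence converges locally uniformly in $\Omega\cap\cC(0,2)$, together with the gradients. It converges to zero below the graph, and the gradients are bounded in $L^p$. The limit belongs to $\cP(0,2)$ and satisfies \eqref{eq:local}.

Let $u$ be as in \eqref{eq:local}, fix $z\in R(0,\rho/4)$ and set
\[
S(r)=\sup_{\cC(z,r)}u,\qquad m(r)=\tu(z-(0,r^p),r),\qquad0<r\le\rho/4.
\]
Lemma~\ref{lem:carleson} gives $m(2r)\le C_0m(r)$. We claim that, for $K\ge4$ and $Kr\le\rho/4$,
\begin{equation}\label{eq:gaffney}
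S(r)\le C(K)m(r)+Ce^{-K}K^{(n+1)/p}S(Kr),
\end{equation}
where the last $C$ is independent of $K$. Translate and scale so that $z=0$, $\psi(z)=0$ and $r=1$. Let $|X|_*=\max\{|x|_\infty,|y|/(4\Lambda)\}$ and $\eta=(e^{-|X|_*}-e^{-K})_+$. Then $|D\eta|\le\eta+e^{-K}$, and by \eqref{eq:cacc} the function $Y(t)=\int u^p\eta^p\,dX$ satisfies
\[
Y'\le CY+Ce^{-pK}K^{n+1}S(K)^p\quad\text{on }(-3^p,2^p).
\]
Lemma~\ref{lem:carleson} in $\cC(0,K)$ shows that $Y\le C(K)m(1)^p$ on $(-3^p,-2^p)$. Gronwall's inequality and (B) now give \eqref{eq:gaffney}.

Fix $K=2^i\ge4$ so large that $Ce^{-K}K^{(n+1)/p}C_0^i\le1/2$. Then
\[
\frac{S(r)}{m(r)}\le C+\frac12\frac{S(Kr)}{m(Kr)} .
\]
By \eqref{eq:local} the quotient is bounded for $\rho/(4K)<r\le\rho/4$, and therefore it is bounded for all $r\le\rho/4$. Since $m(2r)\le C\tu(z,r)$ by Lemma~\ref{lem:carleson}, we obtain
\begin{equation}\label{eq:backward}
\sup_{\cC(z,2r)}u\le C\tu(z,r)\le C\sup_{\cC(z,r)}u,\qquad z\in R(0,\rho/4),\quad r\le\rho/8 .
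\end{equation}

Finally, multiply $u$ by a constant so that $\tu(0,1)=1$, and let $\rho\to\infty$. By iteration of \eqref{eq:backward}, these functions are uniformly bounded from above on compact subsets of $\R^{n+2}$ and from below on compact subsets of $\Omega$. By \eqref{eq:cacc} and (C), a subsequence converges to some $u\in\cP$ that satisfies \eqref{eq:backward} for all $z$ and $r$. The argument in \eqref{eq:muupper} and Lemma~\ref{lem:cfms} give
\[
\mu(R(z,4r))\le Cr^{n+1}\sup_{\cC(z,8r)}u^{p-1}\le Cr^{n+1}\tu(z,r)^{p-1}\le C\mu(R(z,2r)).\qedhere
\]
\end{proof}

\section{Characterizations of parabolic $A_\infty$ on the boundary}

This section contains the main result. The first two conditions below concern the graph, and the last three concern the equation.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $0<\gamma<1$, and let $\psi$ be Lipschitz continuous in the parabolic metric. Then the following five statements are equivalent.
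\begin{enumerate}[(i),topsep=5pt,itemsep=5pt]
\item The function $\psi$ satisfies \eqref{eq:diff}.
\item There is a constant $C_\psi$ such that, for every $R=R(z_0,r)$,
\[
\int_R\int_0^r\beta(z,s)^2\,\frac{ds}s\,dz\le C_\psi|R| .
\]
\item There are $1<q<\infty$ and $C$ such that, for every $u\in\cP$, the measure $\mu_u$ is absolutely continuous and $[w_u]_{A_q^+(\gamma)}\le C$.
\item For every $u\in\cP$, the measure $\mu_u$ is absolutely continuous and $w_u\in A_q^+(\gamma)$ for some $1<q<\infty$.
\item For some $u\in\cP$, the measure $\mu_u$ is absolutely continuous and $w_u\in A_q$ for some $1<q<\infty$.
\end{enumerate}
If {\rm(ii)} holds, then $q$ and $C$ in {\rm(iii)} depend only on $n,p,M,\gamma$ and $C_\psi$.
\end{theorem}

It is clear that (iii) implies (iv). A doubling weight in $A_q^+(\gamma)$ belongs to $A_q$, because every rectangle lies in the upper part of a rectangle of comparable size. Hence (iv) implies (v) by Lemma~\ref{lem:doubling}. The following subsections deal with the remaining implications.

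\subsection{Difference condition}

We prove that (i) and (ii) are equivalent. Let
\[
\Delta(z,s)^2=s^{-2-p}\int_{-s^p}^{s^p}|\psi(x,t+\tau)-\psi(x,t)|^2\,d\tau .
\]
By Fubini's theorem, $(2+p)\int_0^r\Delta(z,s)^2\,ds/s$ differs from the inner integral in \eqref{eq:diff} by at most $2M^2$. Thus (i) is condition (ii) with $\Delta$ in place of $\beta$. Differences in time annihilate functions of $x$, so
\[
\fint_{R(z,s)}\Delta(z',s)^2\,dz'\le C\beta(z,2s)^2 .
\]
Integration in $z$ and $s$ shows that (ii) implies (i). Conversely, let $\beta_t(x,s)$ be defined as $\beta$, but for the function $\psi(\cdot,t)$ on the cube $Q(x,s)$. Then
\[
\beta(z,s)^2\le2\beta_t(x,s)^2+C\fint_{Q(x,s)}\Delta(x',t,s)^2\,dx' .
\]
Dorronsoro's theorem~\cite{Dorronsoro} for Lipschitz functions gives $\int_{Q(x_0,r)}\int_0^r\beta_t(x,s)^2\,\frac{ds}s\,dx\le Cr^n$ for every $t$. Hence (i) implies (ii).

\subsection{Logarithmic estimate}

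We prove that (ii) implies (iii). The main step is the following local estimate, which is valid for every $\psi$. The integrand on the left is understood to be infinite where $w=0$.

\begin{proposition}\label{prop:log}
Let $0<\gamma<1$, $R=R(z_0,r)$ and $u\in\cP(z_0,4r)$. For every measurable set $F\subset R^+(\gamma)$ we have
\[
\int_F\log\biggl(1+\frac{\mu(R^-(\gamma))}{|R^-(\gamma)|\,w}\biggr)dz\le C|R|+C\iint_{T_{K_1}(F,r)\cap\{z\in2R\}}\beta(z,s)^2\,\frac{ds\,dz}s,
\]
where $K_1=K_1(n,p,M)$ and $C=C(n,p,M,\gamma)$.
\end{proposition}

\begin{proof}
We may assume that $r=1$, $z_0=0$ and $\tu(0,1)=1$. Then $\mu(R^-(\gamma))\le C$ by Lemma~\ref{lem:cfms}, so it suffices to estimate $\int_F\log(1+1/w)$. In this proof $\nabla=(\nabla_x,\partial_s)$, the divergence is taken in $(x,s)$, and $e$ is the unit vector in the $s$-direction.

\emph{Step 1: the equation for the quotient.}
Let $J=\partial_sh$. We have $(Du)\circ\Gamma=\mathbf B\nabla\tu$, where $\mathbf B(\xi',\xi'')=(\xi'-\xi''\nabla_xh/J,\xi''/J)$. The matrix $\mathbf B$ and its inverse are bounded. With $\mathcal A(\xi)=\mathbf B^Ta(\mathbf B\xi)$, a change of variables turns \eqref{eq:pde} into
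\[
\partial_t(J\tu^{p-1})=\dv\bigl(J\mathcal A(\nabla\tu)+\tu^{p-1}(\partial_th)e\bigr).
\]
Define
\[
\omega=J(\tu/s)^{p-1},\qquad v=\log\omega,\qquad\zeta=s\nabla\log(\tu/s).
\]
Then $\nabla\tu=(\tu/s)(e+\zeta)$. By the homogeneity of $\mathcal A$,
\begin{equation}\label{eq:omega}
s^{p-1}\partial_t\omega=\dv\bigl(\omega(\bb+V)\bigr),
\end{equation}
where $\bb=\mathcal A(e)$, $V=W+J^{-1}s^{p-1}(\partial_th)e$ and $W=\mathcal A(e+\zeta)-\mathcal A(e)$. From \eqref{eq:h} we obtain
\begin{equation}\label{eq:VW}
V=W+O(\beta),\qquad s\nabla v=(p-1)\zeta+O(\beta).
\end{equation}
The standard inequalities for $a$ give
\begin{equation}\label{eq:mono}
\cE:=W\cdot\zeta\approx(1+|\zeta|)^{p-2}|\zeta|^2,\qquad|W|\le C(1+|\zeta|)^{p-2}|\zeta| .
\end{equation}
The vector $\bb$ is a smooth function of $\nabla h$, namely
\begin{equation}\label{eq:b}
\bb=\frac{(1+|\nabla_xh|^2)^{p/2}}{J^p}\biggl(-\frac{J\nabla_xh}{1+|\nabla_xh|^2},\,1\biggr).
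\end{equation}

\emph{Step 2: the multiplier.}
We construct a function $g$ and a vector field $Z$, close to $g\bb$, that satisfy a continuity equation. For $L\ge1$ consider the averaged slope
\[
P(z,s)=\frac1L\int_s^{s\exp L}\nabla_xh(z,s')\,\frac{ds'}{s'} .
\]
By \eqref{eq:h}, we have $|P|\le M$ and $|s\nabla P|+|s^p\partial_tP|\le C/L$ with $C$ independent of $L$. Let
\[
g_0=\frac{\Lambda^p}{(1+|P|^2)^{p/2}},\qquad Z_0=-\frac{\Lambda P}{1+|P|^2},
\]
and
\[
g=g_0+\frac sp\,\partial_sg_0,\qquad Z=\Bigl(\partial_s(sZ_0),\ 1-s\dv_xZ_0+\frac{s^p}p\,\partial_tg_0\Bigr).
\]
Since $s^{p-1}g=\partial_s(s^pg_0/p)$, we have
\begin{equation}\label{eq:cont}
\partial_t(s^{p-1}g)=\dv Z .
\end{equation}
We fix $L=L(n,p,M)$ so large that $g\approx1$ and $Z\cdot e\ge1/2$.

Set $\kappa(z,s)=\beta(z,s\exp L)$. By \eqref{eq:betamono} and \eqref{eq:h}, the quantities $\beta$, $J-\Lambda$, $P-\nabla_xh$, $s\nabla P$, $s^p\partial_tP$ and $s^2\nabla\partial_sP$ are all $O(\kappa)$. A comparison with \eqref{eq:b} shows that
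\begin{equation}\label{eq:gZ}
g\bb-Z=O(\kappa),\qquad s\nabla g=O(\kappa).
\end{equation}
Every second derivative of $h$ in $(x,s)$ is the divergence of a smooth field of size $O(\kappa)$. Indeed,
\[
\nabla\partial_sh=\nabla(J-\Lambda),\qquad\partial_{x_i}\partial_{x_j}h=\partial_s(s\,\partial_{x_i}\partial_{x_j}h)-\partial_{x_i}(s\,\partial_s\partial_{x_j}h).
\]
The function $g\dv\bb$ is a linear combination of these derivatives, with bounded coefficients whose gradients are $O(\kappa/s)$. Hence there is a smooth field $H$ such that
\begin{equation}\label{eq:divb}
g\dv\bb=\dv H+O(\kappa^2/s),\qquad H=O(\kappa).
\end{equation}

\emph{Step 3: a differential inequality.}
Let $\Phi=\Phi(v)=\log(1+\exp(-v))=\log(1+1/\omega)$ and $\theta=\Phi''-\Phi'$. Then $0\le-\Phi'\le\theta$ and $0\le\Phi''\le\theta\le2$. Since $\omega$ is continuous and positive, the chain rule for \eqref{eq:omega} is justified by a mollification in time. It gives
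\[
s^{p-1}\partial_t\Phi=\dv(\Phi'V)-\theta V\cdot\nabla v+\Phi'\dv\bb+\Phi'\bb\cdot\nabla v .
\]
We multiply by $g$ and use \eqref{eq:cont} and \eqref{eq:divb} to obtain
\begin{align*}
&\partial_t(s^{p-1}g\Phi)-\dv\bigl(\Phi Z+\Phi'(gV+H)\bigr)\\
&\qquad=-g\theta V\cdot\nabla v-\Phi'V\cdot\nabla g+\bigl(\Phi'(g\bb-Z)-\Phi''H\bigr)\cdot\nabla v+\Phi'O(\kappa^2/s).
\end{align*}
Because \eqref{eq:cont} is exact, the unbounded function $\Phi$ does not appear on the right-hand side. By \eqref{eq:VW} and \eqref{eq:gZ}, this side is at most
\[
\frac\theta s\bigl(-c\,\cE+C\kappa(|W|+|\zeta|)+C\kappa^2\bigr).
\]
For every $\varepsilon>0$ we have $\kappa(|W|+|\zeta|)\le\varepsilon\cE+C(\varepsilon)\kappa^2$. For large $|\zeta|$ this follows from \eqref{eq:mono} and $\kappa\le M$, and for bounded $|\zeta|$ it follows from $|W|+|\zeta|\le C\cE^{1/2}$. Therefore
\begin{equation}\label{eq:diffineq}
\partial_t(s^{p-1}g\Phi)-\dv\bigl(\Phi Z+\Phi'(gV+H)\bigr)\le\frac\theta s\,(C\kappa^2-c\,\cE).
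\end{equation}

\emph{Step 4: the test function.}
Let $\mathcal T=Z\cdot\nabla-s^{p-1}g\,\partial_t$, and let $\chi$ be given by Lemma~\ref{lem:cutoff} for the set $F$ and $0<\varepsilon<1$. Since $Z$ and $g$ are bounded and $Z\cdot e\ge1/2$, we can fix $K$ so large that
\begin{equation}\label{eq:Tchi}
\mathcal T\chi\ge\tfrac14\partial_s\chi\ge0 .
\end{equation}
Let $0\le\eta\le1$ be a smooth function that equals one on $R^+(\gamma)\times[0,1]$ and has compact support in $(2R\cap\{t>\gamma/2\})\times[0,2)$. The function $\phi=\eta\chi$ has compact support in $\{s>0\}$. It satisfies $s|\nabla\phi|\le C$ and $\iint|\nabla\phi|\le C$, because $\int_0^\infty\partial_s\chi\,ds=1$.

We test \eqref{eq:diffineq} with $\phi^p$. Since $|gV+H|\le C(1+\cE^{(p-1)/p})$, Young's inequality gives
\[
|\Phi'(gV+H)\cdot\nabla\phi^p|\le c\,\frac\theta s\,\cE\phi^p+C|\nabla\phi|
\]
with the constant $c$ of \eqref{eq:diffineq}. Consequently,
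\[
\iint\Phi\,\mathcal T\phi^p\le C+C\iint\frac{\kappa^2}s\,\phi^p .
\]
On the support of $\eta$, Lemma~\ref{lem:carleson} gives $\tu(z,s)\ge cs^N$, and thus $\Phi\le C(1+|\log s|)$. It follows that $\iint\Phi\chi^p|\mathcal T\eta^p|\le C$. Using \eqref{eq:Tchi} and $\Phi\ge0$, we arrive at
\begin{equation}\label{eq:almost}
\int_F\int_0^1\Phi\,\partial_s\chi^p\,ds\,dz\le C+C\iint\frac{\kappa^2}s\,\phi^p\le C+C\iint_{T_{4K}(F,1)\cap\{z\in2R\}}\frac{\beta^2}s .
\end{equation}
In the last step we took $s\exp L$ as a new variable and used $\beta\le M$ on scales larger than one.

For $z\in F$, the measure $\partial_s\chi^p\,ds$ is a probability measure on $[\varepsilon/(4K),\varepsilon/K]$. By Lemma~\ref{lem:cfms} and the differentiation of measures with respect to parabolic rectangles, $\limsup_{s\to0}\omega(z,s)\le Cw(z)$ for almost every $z$. Letting $\varepsilon\to0$ and using Fatou's lemma, we find that $\int_F\log(1+1/(Cw))$ is bounded by the right-hand side of \eqref{eq:almost}. This proves the claim with $K_1=4K$.
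\end{proof}

\begin{proof}[Proof that {\rm(ii)} implies {\rm(iii)}]
Let $u\in\cP$, let $R$ be a parabolic rectangle and set $\lambda=\mu(R^-(\gamma))/|R^-(\gamma)|$. Proposition~\ref{prop:log} with $F=R^+(\gamma)$ gives $\fint_{R^+(\gamma)}\log(1+\lambda/w)\le C_1$, where $C_1=C(1+C_\psi)$. With $\delta=\exp(-4C_1)$, Chebyshev's inequality yields
\begin{equation}\label{eq:sublevel}
|R^+(\gamma)\cap\{w<\delta\lambda\}|\le\tfrac14|R^+(\gamma)| .
\end{equation}
Since $w_{R^-(\gamma)}\le\lambda$, Theorem~\ref{thm:KM} gives the required bound for $[w]_{A_q^+(\gamma)}$.

It also follows from \eqref{eq:sublevel} that $\lambda\le2\delta^{-1}w_{R^+(\gamma)}$. Apply this to $R=R(z,r)$, multiply by a nonnegative continuous function $f(z)$ with compact support, integrate in $z$ and let $r\to0$. We obtain $\int f\,d\mu\le2\delta^{-1}\int fw\,dz$. Hence $\mu$ is absolutely continuous.
\end{proof}

\subsection{Square function estimate}

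We turn to the converse direction. In the next two results $F$ is a nonempty measurable subset of $R=R(z_0,r)$, and $u$ is a positive solution in an open set containing $\Gamma(T_{5K_0}(F,r))$. We assume that, for some $A\ge1$,
\begin{equation}\label{eq:linear}
s/A\le\tu(z,s)\le As\quad\text{for every }(z,s)\in T_{5K_0}(F,r).
\end{equation}
Constants may depend on $A$. Define
\[
\sigma=\begin{cases}p,&1<p\le2,\\[2pt]\dfrac{2(p-1)}{p-2},&p>2,\end{cases}
\qquad\nu=\frac{\sigma+p-2}2>0,\qquad\cV(\xi)=|\xi|^{\nu-1}\xi .
\]

\begin{lemma}\label{lem:square}
Assume \eqref{eq:linear}. Then $\cV(Du)$ has a weak spatial gradient in $L^2_{\mathrm{loc}}$ and
\[
\int_{\Gamma(T_2(F,r/4))}|D[\cV(Du)]|^2\,d(X,t)\,dX\,dt\le C|R| .
\]
\end{lemma}

\begin{proof}
Let $f=\partial_t(u^{p-1})=\dv a(Du)$, and let $a'$ denote the Jacobian matrix of $a$ at $Du$. It is symmetric, its eigenvalues are comparable to $|Du|^{p-2}$, and $a'Du=(p-1)a(Du)$. In the open set $\{Du\ne0\}$ we may differentiate the equation. Each spatial derivative $u_i$ satisfies
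\[
(p-1)u^{p-2}\partial_tu_i+(p-2)\frac fu\,u_i=\dv(a'Du_i).
\]
Let $G$ be a smooth function on $\R^{n+1}$ that vanishes near the origin. We write $G$, $G_i$ and $G_{ij}$ for $G$ and its partial derivatives evaluated at $Du$. Multiply the last equation by $uG_i$ and sum over $i$. The left-hand side becomes
\[
(p-1)\partial_t(u^{p-1}G)-(p-1)fG+(p-2)f\sum_iu_iG_i ,
\]
and the right-hand side becomes
\[
\dv\bigl(u\,a'DG-(p-1)G\,a(Du)\bigr)+(p-1)fG-u\sum_{i,j}G_{ij}\,a'Du_i\cdot Du_j .
\]
Here $DG$ is the gradient of the composite function. With $G^*=2(p-1)G-(p-2)\sum_iu_iG_i$ we obtain
\begin{equation}\label{eq:bochner}
u\sum_{i,j}G_{ij}\,a'Du_i\cdot Du_j=fG^*-(p-1)\partial_t(u^{p-1}G)+\dv\bigl(u\,a'DG-(p-1)G\,a(Du)\bigr).
\end{equation}
Since $Du$ is continuous, all terms vanish near $\{Du=0\}$, and \eqref{eq:bochner} holds everywhere.

Let $\Upsilon$ be smooth and convex, with $\Upsilon=0$ on $[0,1]$ and $\Upsilon'=1$ on $[2,\infty)$. For $k>1$ and $\tau>0$ take $G(\xi)=\tau\Upsilon(|\xi|^k/\tau)$. Writing $\Upsilon'$ for $\Upsilon'(|Du|^k/\tau)$, we have
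\[
0\le G\le\Upsilon'|Du|^k,\qquad|G_i|\le k\Upsilon'|Du|^{k-1},\qquad(G_{ij})\ge c\,\Upsilon'|Du|^{k-2}I .
\]
The left-hand side of \eqref{eq:bochner} is therefore at least $cu\Sigma^2$, where $\Sigma^2=\Upsilon'|Du|^{k+p-4}|D^2u|^2$. Moreover, $|a'DG|\le C\Sigma|Du|^{(k+p-2)/2}$. Testing \eqref{eq:bochner} with $\phi^2$, where $0\le\phi\le1$ is smooth and has compact support, gives
\begin{equation}\label{eq:tested}
c\int u\Sigma^2\phi^2\le\int fG^*\phi^2+C\,\mathcal I(\phi),\qquad\mathcal I(\phi)=\int\bigl(u^{p-1}|\partial_t\phi|+|D\phi|+u|D\phi|^2\bigr).
\end{equation}
Here and in the next three paragraphs, $C$ also depends on the maximum of $|Du|$ on the support of $\phi$.

First let $k=p$. Then $|fG^*|\le C\Sigma$, so \eqref{eq:tested} bounds $\Sigma$ in $L^2_{\mathrm{loc}}$ uniformly in $\tau$. Thus $|Du|^{p-2}|D^2u|$, extended by zero to $\{Du=0\}$, belongs to $L^2_{\mathrm{loc}}$. A multiple of this function dominates the gradients of the smooth fields $\Upsilon'a(Du)$, which converge to $a(Du)$ as $\tau\to0$. Hence $a(Du)$ has a weak spatial gradient in $L^2_{\mathrm{loc}}$. In particular, $f$ and $\partial_tu$ belong to $L^2_{\mathrm{loc}}$.

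Now let $k=\sigma$ and let $\tau\to0$ in \eqref{eq:tested}. The same approximation shows that $\cV(Du)$ has a weak spatial gradient, and
\begin{equation}\label{eq:limit}
c\int u\,|D[\cV(Du)]|^2\phi^2\le\bigl(2(p-1)-(p-2)\sigma\bigr)\int f|Du|^\sigma\phi^2+C\,\mathcal I(\phi).
\end{equation}
If $p>2$, the coefficient of the first integral on the right is zero by the choice of $\sigma$.

If $p\le2$, this coefficient is positive, and we need an upper bound for the integral. Let $\eta=u^{p-1}\phi^2$. By convexity,
\[
\tfrac1p|Du(t+\tau)|^p-\tfrac1p|Du(t)|^p\ge a(Du(t))\cdot\bigl(Du(t+\tau)-Du(t)\bigr).
\]
We multiply by $\eta$, integrate, and integrate by parts in $X$ on the right. Dividing by $\tau$ and letting $\tau\to0$ from both sides, we obtain
\[
\frac1p\int|Du|^p\,\partial_t\eta=\int\bigl(f\eta+a(Du)\cdot D\eta\bigr)\partial_tu .
\]
Since $f=(p-1)u^{p-2}\partial_tu$, this reads
\[
\frac{p-1}p\int f|Du|^p\phi^2+\frac1{p-1}\int uf^2\phi^2=\frac1p\int u^{p-1}|Du|^p\partial_t\phi^2-\frac1{p-1}\int uf\,a(Du)\cdot D\phi^2 .
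\]
Young's inequality gives $\int f|Du|^p\phi^2\le C\,\mathcal I(\phi)$. Thus the left-hand side of \eqref{eq:limit} is at most $C\,\mathcal I(\phi)$ for every $p$.

It remains to choose $\phi$. Let $\phi\circ\Gamma=\chi(z,s)\eta_0(s/r)$, where $\chi$ is given by Lemma~\ref{lem:cutoff} with $K=K_0$, and $\eta_0$ is a cutoff function that equals one on $[0,1/4]$ and vanishes on $[1/2,\infty)$. The support of $\phi$ lies in $\Gamma(T_{4K_0}(F,r/2))$. Each of its points is the center of a parabolic cylinder of radius $cs$ contained in $\Gamma(T_{5K_0}(F,r))$. There $u\approx s$, so a rescaled form of (C) gives $|Du|\le C(A)$ on the support of $\phi$. On this set $z\in CR$, and the integrand in $\mathcal I(\phi)$ is at most $C(\partial_s\chi+1/r)$. Hence $\mathcal I(\phi)\le C|R|$. Finally, $\phi\to1$ on $\Gamma(T_2(F,r/4))$ as $\varepsilon\to0$, and $u\approx d$ there.
\end{proof}

\subsection{Carleson condition}

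We prove that (v) implies (ii). The square function controls how well $u$ is approximated by affine functions, and the zero sets of these functions approximate the graph.

\begin{proposition}\label{prop:beta}
Assume \eqref{eq:linear}. Then
\[
\int_F\int_0^r\beta(z,s)^2\,\frac{ds}s\,dz\le C(n,p,M,A)|R| .
\]
\end{proposition}

\begin{proof}
Let $L=14A^2$, $r_1=r/(8L+4)$ and $T=T_1(F,r_1)$. Since $\beta\le M$, it suffices to integrate over $s\le r_1$. For $(z,s)\in T$ consider the box
\[
\cW(z,s)=\{(x',y,t'):(x',t')\in R(z,s),\ 2\Lambda s<y-\psi(z)<L\Lambda s\}.
\]
By \eqref{eq:ds} and $M\le\Lambda/2$, a point $\Gamma(z',s')$ of this box has $s\le s'\le(2L+1)s$. Hence $\cW(z,s)\subset\Gamma(T_2(F,r/4))$, and in this box $u\approx s$ and $|Du|\le C$. In the same way, \eqref{eq:linear} and the choice of $L$ give
\begin{equation}\label{eq:layers}
u\le7As\ \text{ if }y-\psi(z)<3\Lambda s,\qquad u\ge8As\ \text{ if }y-\psi(z)>(L-1)\Lambda s
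\end{equation}
in $\cW(z,s)$. Let $\ell_{z,s}$ be an affine function of $X$ that attains the minimum in
\[
\alpha(z,s)=\min_\ell\frac1s\fint_{\cW(z,s)}|u-\ell| ,
\]
and set $\alpha=0$ outside $T$. Note that $\fint_{\cW(z,s)}|\ell_{z,s}|\le Cs$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:alpha}
\alpha(z,s)\le Cs\fint_{\cW(z,s)}|D[\cV(Du)]| .
\end{equation}
By scaling, let $s=1$. Write $\cW(z,1)=U\times I$ and $E(t)=\int_U|D[\cV(Du)]|\,dX$. Define the bounded vector $\xi(t)$ by $\cV(\xi(t))=\fint_U\cV(Du)\,dX$. For almost every $t\in I$,
\begin{equation}\label{eq:slice}
\int_U\bigl(|Du-\xi(t)|+|a(Du)-a(\xi(t))|\bigr)\,dX\le C\int_U|\cV(Du)-\cV(\xi(t))|\,dX\le CE(t).
\end{equation}
The second inequality is Poincar\'e's. For the first one, note that $\fint_U|Du|^\nu\,dX\ge2c_1>0$ by \eqref{eq:layers} and the bound $|Du|\le C$. If $|\xi(t)|^\nu\ge c_1$, the inequality holds pointwise for the integrands. Otherwise the middle term is bounded from below, while the left-hand side is bounded.

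Let $\ell_t$ be the affine function with gradient $\xi(t)$ and with the same mean over $U$ as $u(\cdot,t)$. Then $\int_U|u(\cdot,t)-\ell_t|\le CE(t)$. Fix a nonnegative bump function $\eta$ in $U$ and a norm on affine functions, and let $\Theta=(\ell_t-\ell_{t'})\eta$. The equation and \eqref{eq:slice} give
\begin{align*}
\int_U\bigl(u(\cdot,t)^{p-1}-u(\cdot,t')^{p-1}\bigr)\Theta\,dX&=-\int_{t'}^t\int_U\bigl(a(Du)-a(\xi(\tau))\bigr)\cdot D\Theta\,dX\,d\tau\\
&\le C\|\ell_t-\ell_{t'}\|\int_IE .
\end{align*}
The difference on the left equals $u(\cdot,t)-u(\cdot,t')$ times a function comparable to one. The left-hand side is thus at least $c\|\ell_t-\ell_{t'}\|^2-C(E(t)+E(t'))\|\ell_t-\ell_{t'}\|$. Hence $\|\ell_t-\ell_{t'}\|\le C(E(t)+E(t')+\int_IE)$. Choosing $t'$ with $E(t')\le\fint_IE$ and using $\ell_{t'}$ in the definition of $\alpha$, we obtain \eqref{eq:alpha}.

A point $\Gamma(z',s')$ lies in $\cW(z,s)$ only if $s\approx s'$ and $\|z-z'\|<s$. Therefore \eqref{eq:alpha}, H\"older's inequality, Fubini's theorem and Lemma~\ref{lem:square} give
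\begin{equation}\label{eq:alphasum}
\iint\alpha(z,s)^2\,\frac{ds\,dz}s\le C|R| .
\end{equation}

\emph{Step 2.} Let $z\in F$, $s\le r_1$ and $z'\in R(z,s)$. Write $\delta(z')=\dist(z',F)<s$ and $X'=(x',\psi(z'))$. Consider the chain
\[
\cW(z,s),\ \cW(z',s),\ \cW(z',s/2),\ \dots,\ \cW(z',2^{-j}s),\ \dots,
\]
continued as long as $2^{-j}s\ge\delta(z')$. Two consecutive boxes intersect in a box of comparable dimensions, whose distance from $X'$ is at most a multiple of its side length. The difference of the corresponding affine functions at $X'$ is therefore bounded by $C2^{-j}s$ times the sum of the two values of $\alpha$. Also $|\ell_{z',2^{-j}s}(X')|\le C2^{-j}s$. Summing along the chain, we obtain
\begin{equation}\label{eq:chain}
\frac{|\ell_{z,s}(X')|}s\le C\alpha(z,s)+C\sum_{j=0}^\infty2^{-j}\alpha(z',2^{-j}s)+C\,\frac{\delta(z')}s .
\end{equation}
If $\alpha(z,s)$ is below a small constant, then \eqref{eq:layers} shows that $\partial_y\ell_{z,s}\ge c$. In this case $|\ell_{z,s}(X')|\ge c|\psi(z')-\ell(x')|$, where the graph of the affine function $\ell$ is the zero set of $\ell_{z,s}$. It follows from \eqref{eq:chain} that
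\[
\beta(z,s)^2\le C\alpha(z,s)^2+C\fint_{R(z,s)}\biggl(\sum_{j=0}^\infty2^{-j}\alpha(z',2^{-j}s)^2+\frac{\delta(z')^2}{s^2}\mathbf 1_{\{\delta(z')<s\}}\biggr)dz' .
\]
For larger $\alpha(z,s)$ the same inequality holds because $\beta\le M$. We integrate it over $F\times(0,r_1)$ with respect to $dz\,ds/s$. By Fubini's theorem and \eqref{eq:alphasum}, the terms with $\alpha$ contribute at most $C|R|$. The same is true for the last term, since $z'\in2R$ and $\int_\delta^\infty\delta^2s^{-3}\,ds\le1/2$.
\end{proof}

\begin{proof}[Proof that {\rm(v)} implies {\rm(ii)}]
Let $u$ be as in (v). Since $w\in A_q$ is doubling, Lemma~\ref{lem:cfms} gives
\begin{equation}\label{eq:uw}
(\tu(z,s)/s)^{p-1}\approx w_{R(z,s)}
\end{equation}
for all $z$ and $s$. Constants now depend also on $q$ and on the $A_q$ constant of $w$. Fix $R=R(z_0,r)$ and normalize $u$ so that $w_{2R}=1$. The average of $w^{1/(1-q)}$ over $2R$ is then bounded. By the weak type estimate for the Hardy--Littlewood maximal function in the parabolic metric, there is a set $F\subset R$ with $|F|\ge\frac34|R|$ such that the averages of $w$ and $w^{1/(1-q)}$ over $R(z,s)$ are at most $C$ for $z\in F$ and $s\le r$. Jensen's inequality shows that $w_{R(z,s)}\approx1$ for these $z$ and $s$. By doubling and \eqref{eq:uw}, condition \eqref{eq:linear} holds with $A$ independent of $R$. Proposition~\ref{prop:beta} and Chebyshev's inequality give
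\begin{equation}\label{eq:half}
\biggl|\biggl\{z\in R:\int_0^r\beta(z,s)^2\,\frac{ds}s\le C\biggr\}\biggr|\ge\frac12|R| .
\end{equation}

We conclude by the John--Str\"omberg argument for Carleson measures, compare~\cite{DS}. A dyadic rectangle $S$ of generation $j\in\mathbb Z$ is the product of a dyadic cube of side length $2^{-j}$ and a dyadic interval of length $2^{-\lceil pj\rceil}$. These sets are nested, and $S$ contains a parabolic rectangle $R(z,2^{-j-2})$. Fix $j_1\in\mathbb N$. Let
\[
b_S=\sup\{\beta(z,s)^2:z\in S,\ 2^{-j-1}\le s\le2^{-j}\}
\]
if $|j|\le j_1$, and $b_S=0$ otherwise. By \eqref{eq:betamono}, we have $b_S\le C\beta(z,s)^2$ for $z\in S$ and $2^{1-j}\le s\le2^{2-j}$. Hence \eqref{eq:half} gives constants $N$ and $c$, independent of $j_1$, such that every dyadic rectangle $S_0$ has a subset of measure at least $c|S_0|$ on which $\sum_{z\in S\subset S_0}b_S\le N$. Let
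\[
\Xi=\sup_{S_0}\frac1{|S_0|}\sum_{S\subset S_0}b_S|S|<\infty .
\]
The maximal $S\subset S_0$ with $\sum_{S\subset S'\subset S_0}b_{S'}>N$ have total measure at most $(1-c)|S_0|$. The rectangles not contained in any of them contribute at most $N|S_0|$ to the sum. Thus $\Xi\le N+(1-c)\Xi$, that is, $\Xi\le N/c$. Letting $j_1\to\infty$ gives (ii).
\end{proof}

\section{Absolute continuity and singularity of the boundary measure}

The two propositions also describe the absolutely continuous part of $\mu$ when the Carleson condition fails. The set that carries it does not depend on the solution. For caloric measure, compare~\cite{BEFS}.

\begin{theorem}\label{thm:pointwise}
Let $u\in\cP(z_0,r_0)$. For almost every $z\in R(z_0,r_0)$,
\[
w(z)>0\quad\text{if and only if}\quad\int_0^1\beta(z,s)^2\,\frac{ds}s<\infty .
\]
\end{theorem}

\begin{proof}
Let $z$ be a Lebesgue point of $w$ at which $w(z)>0$ and the singular part of $\mu$ has density zero. Lemma~\ref{lem:cfms} shows that $(\tu(z',s)/s)^{p-1}\approx w(z)$ when $s$ is small and $\|z'-z\|\le5K_0s$. Thus $z$ belongs to one of the closed sets $F_j$, $j\in\mathbb N$, defined by the conditions $R(z,6K_0/j)\subset R(z_0,r_0)$ and
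\[
s/j\le\tu(z',s)\le js\quad\text{whenever }\|z'-z\|\le5K_0s\text{ and }0<s\le1/j .
\]
Proposition~\ref{prop:beta}, with $A=j$ and $r=1/j$, applies to compact subsets of $F_j$ of small diameter. Hence the integral of $\beta^2$ is finite almost everywhere in $\{w>0\}$.

Conversely, let $E=\{z:\int_0^1\beta(z,s)^2\,ds/s\le j\}$. Up to a null set, $E\cap R(z_0,r_0)$ is a countable union of compact sets $F$ with the following two properties. First, $F\subset R^+(1/2)$ for some $R=R(z_1,r)$ such that $u\in\cP(z_1,4r)$. Second, $|E\cap R(z,s)|\ge\frac12|R(z,s)|$ for $z\in F$ and $s\le r$. For $(z,s)\in T_{K_1}(F,r)$, the second property and \eqref{eq:betamono} give
\[
\beta(z,s)^2\le C\fint_{R(z,(K_1+1)s)}\mathbf 1_E(z')\,\beta(z',(K_1+2)s)^2\,dz' .
\]
By Fubini's theorem, the right-hand side in Proposition~\ref{prop:log} is finite. Therefore $w>0$ almost everywhere in $F$.
\end{proof}

Condition \eqref{eq:diff} holds in every Lipschitz graph cylinder. More generally, it holds if $|\psi(x,t+\tau)-\psi(x,t)|\le\tau^{1/p}\varepsilon(\tau)$ for $\tau>0$, where $\int_0^\infty\varepsilon(\tau)^2\,d\tau/\tau<\infty$. At the other extreme, the phenomenon of Kaufman and Wu~\cite{KW} occurs for every $p$.

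\begin{corollary}\label{cor:singular}
Let $\psi(x,t)=\sum_{j=0}^\infty2^{-j/p}\cos(2^jt)$. For every $u\in\cP(z_0,r_0)$, the measure $\mu_u$ is nonzero and singular with respect to Lebesgue measure.
\end{corollary}

\begin{proof}
The Weierstrass function $\psi=\psi(t)$ is H\"older continuous of order $1/p$. Let $\eta$ be a Schwartz function whose Fourier transform $\int\eta(\tau)\exp(-i\xi\tau)\,d\tau$ is supported in $(1/2,2)$ and equals one at $\xi=1$. For every constant $\lambda$ and every $j\ge0$,
\[
\biggl|\int\bigl(\psi(t+2^{-j}\tau)-\lambda\bigr)\eta(\tau)\,d\tau\biggr|=\tfrac12\,2^{-j/p}.
\]
Let $\lambda$ be the mean of $\psi$ over $(t-N2^{-j},t+N2^{-j})$. If $N$ is a large constant, the range $|\tau|>N$ contributes at most $\frac142^{-j/p}$. The mean oscillation of $\psi$ over this interval is thus at least $c2^{-j/p}$. Together with \eqref{eq:betamono}, this shows that $\beta(z,s)\ge c$ for all $z$ and $0<s\le1$. By Theorem~\ref{thm:pointwise}, we have $w=0$ almost everywhere, and $\mu\ne0$ by Lemma~\ref{lem:cfms}.
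\end{proof}

Finally, we show that Theorem~\ref{thm:main} fails for $\gamma=0$. In particular, the two-sided classes cannot be used in (iii) or (iv).

\begin{example}\label{ex:lag}
Let $\psi=0$ and $u=\exp(x_1+2t)U(y)$ for $y>0$. With $\varrho=(U^2+U'^2)^{1/2}$, equation \eqref{eq:pde} becomes
\[
(\varrho^{p-2}U')'=(p-1)\bigl(2U^{p-1}-\varrho^{p-2}U\bigr).
\]
This has the form $U''=F(U,U')$, where $F$ is continuous and homogeneous of degree one in the closed first quadrant and $F(U,0)=(p-1)U$. A solution with $U(0)=0$ and $U'(0)=1$ therefore exists for all $y>0$ and is increasing. Then $u\in\cP$ and $w=\exp((p-1)(x_1+2t))$. For $\gamma=0$ and $R=R(0,r)$, the product in \eqref{eq:Aq} grows exponentially in $r$. Hence $w\notin A_q^+(0)$ for every $q$.
\end{example}

\end{document}
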